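\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\HH{{\mathbb H}}
\newcommand\DD{{\mathbb D}}
\newcommand\cC{{\mathcal C}}
\newcommand\cL{{\mathcal L}}
\newcommand\cP{{\mathcal P}}
\newcommand\sys{\operatorname{sys}}
\newcommand\tw{\operatorname{tw}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\al{\alpha}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\ep{\epsilon}
\newcommand\Ga{\Gamma}
\newcommand\bs{{\mathbf s}}

\begin{document}

\title[A Hall's disc for systoles]{Lagrange spectra of Kleinian surface groups and a Hall's disc for systoles}
\author{Claude}
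\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the possible shortest geodesics of doubly degenerate hyperbolic $3$-manifolds homeomorphic to $S\times\RR$, where $S$ is a fixed closed surface. We prove that their complex lengths fill a whole disc tangent to the imaginary axis at $0$, whose radius does not depend on the genus. Near $0$ this is optimal up to the radius. Every point of the disc is a limit of complex lengths of systoles of closed $3$-manifolds fibering with fiber $S$. In particular, the systoles of genus two surface bundles are dense in an interval. We also show that the associated Lagrange spectrum is closed, that fibered manifolds give a dense set of its values, and that it contains a Hall's ray.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

To an irrational number $x$ one attaches the approximation constant
$$
k(x):=\limsup_{q\to\infty}\frac{1}{q\,\|qx\|},
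$$
where $\|\cdot\|$ is the distance to $\ZZ$. The finite values of $k$ form the Lagrange spectrum. Three of its features, for which we refer to \cite{CF}, are the model for this paper.
\begin{enumerate}
\item It is closed.
\item Periodic continued fractions produce a dense subset of it.
\item It contains a half-line, known as \emph{Hall's ray} \cite{Hall}.
\end{enumerate}
Geometrically, $2/k(x)$ is the lower limit of the squared systole along a ray of unit area flat tori directed by $x$. So (3) says that every small positive number is an asymptotic systole. Analogues of these statements are known for geodesic flows in negative curvature \cite{Mau,PP} and for the Teichm\"uller flow on translation surfaces \cite{HMU}.

Continued fractions also govern hyperbolic $3$-manifolds. For punctured torus groups, Minsky \cite{Mi1} showed that the partial quotients of the end invariants predict the complex lengths of the short geodesics, up to a bounded error. The same holds for arbitrary surfaces, with subsurface projections in place of partial quotients \cite{Mi3,BCM}. Because of the error, these theorems do not tell which lengths actually occur. The manifolds concerned are quasiconformally rigid, so one cannot adjust a length by deforming the structure. For closed manifolds, Douba and Huang \cite{DH} proved that systoles are dense in $(0,+\infty)$, by a construction which gives no bound on the topology.

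In this paper we ask which small systoles occur when the surface is fixed. We have not seen this question stated in print, and we know of no earlier result producing an interval of values. We answer it up to a multiplicative constant, for complex lengths as well as real ones, and we establish the analogues of (1), (2) and (3).

\subsection{Doubly degenerate manifolds}

Let $S=S_g$ be the closed oriented surface of genus $g\geq2$. A complete oriented hyperbolic manifold $M\cong S\times\RR$ is \emph{doubly degenerate} if it has no cusps and its limit set is the whole sphere. The basic examples are the infinite cyclic covers of closed hyperbolic manifolds fibering over the circle with fiber $S$. We call these covers \emph{periodic}.

A closed geodesic has a \emph{complex length} $L=\ell+i\theta$, where $\ell>0$ is its length and $\theta\in(-\pi,\pi]$ is the rotation angle of its holonomy. The \emph{systole} $\sys(M)$ is the infimum of the lengths of closed geodesics, and $M$ has \emph{bounded geometry} if $\sys(M)>0$.

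\subsection{A Hall's disc for complex lengths}

For $c>0$ set
$$
\DD(c):=\{L\in\CC\setminus\{0\}\ ;\ |L|^2\leq c\re L\}.
$$
This is the closed disc with diameter $[0,c]$, with the origin removed. The map $L\mapsto 2\pi i/L$ sends it onto the horoball $\{\im\omega\geq2\pi/c\}$.

\begin{thm}\label{thm:disc}
There is an absolute constant $c>0$ such that the following holds for every $g\geq2$ and every $L\in\DD(c)$.
\begin{enumerate}
\item There is a doubly degenerate manifold $M\cong S_g\times\RR$ whose systole is attained, and all of whose shortest closed geodesics have complex length $L$.
\item There are closed hyperbolic $3$-manifolds $N_n$, fibering over the circle with fiber $S_g$, and numbers $L_n\to L$, such that all the shortest closed geodesics of $N_n$ have complex length $L_n$.
\end{enumerate}
\end{thm}

The shape of the region cannot be improved. By \cite{Mi3,BCM}, there is $C_g$ such that every sufficiently short primitive geodesic of a doubly degenerate $M\cong S_g\times\RR$ has complex length in $\DD(C_g)$. Thus, near the origin, the set of complex lengths of systoles lies between two discs.

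\begin{cor}\label{cor:bundles}
For each $g\geq2$, the systoles of closed hyperbolic $3$-manifolds fibering with fiber $S_g$ are dense in $(0,c]$. In particular, so are the systoles of closed hyperbolic $3$-manifolds of Heegaard genus at most $5$.
\end{cor}

\subsubsection{Relations with other results in the literature}

Hall obtained his ray by adding two Cantor sets, one for the past of a continued fraction and one for its future. We also move the two ends of the manifold independently, but along paths, and we conclude by a degree argument. The difficulty is that no curve other than the chosen one may become short along the way. This requires paths of laminations with uniformly bounded subsurface projections.

Such paths were constructed in certain genera by Leininger and Schleimer \cite{LS2}. Chaika and Hensel proved that cobounded laminations form a path connected set for $g\geq5$ \cite{CH1}, and gave a uniform version in large genus \cite{CH2}. We need genus two, from which all other genera and the uniformity of $c$ follow by covering. There we obtain the paths by a finite subdivision rule, starting from Gabai's connectivity theorem \cite{Ga}. The method gives no numerical value of $c$, and it does not apply to the punctured torus, whose space of ending laminations is totally disconnected.

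\subsection{Closure of the spectrum and density of periodic values}

For a doubly degenerate $M$, let $\sys_+(M)$ be the lower limit of the lengths of closed geodesics exiting the positive end. We define the \emph{Lagrange spectrum} of $S$, and its set of periodic values, by
\begin{align*}
\cL(S)&:=\{\sys_+(M)\ ;\ M\cong S\times\RR\text{ doubly degenerate of bounded geometry}\},\\
\cP(S)&:=\{\sys(M)\ ;\ M\cong S\times\RR\text{ periodic}\}.
\end{align*}
With this normalization a Hall's ray is an interval adjacent to $0$.

\begin{thm}\label{thm:closure}
For every $g\geq 2$, the spectrum $\cL(S_g)$ is the closure of $\cP(S_g)$ in $(0,+\infty)$.
\end{thm}

\begin{cor}[Hall's ray]\label{cor:ray}
For every $g\geq2$ we have $(0,c]\subset\cL(S_g)$.
\end{cor}

\subsubsection{Relations with other results in the literature}

Theorem \ref{thm:closure} rests on a formula for $\sys_+$ as the lower limit of a continuous function along an orbit of a subshift of finite type. Once the formula is known, one closes up and concatenates finite words. This last step is Cusick's argument \cite{CF}, in the symbolic form that Hubert, Marchese and Ulcigrai \cite{HMU} used for Rauzy--Veech induction.

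\subsection*{Structure of the paper}

The results that we quote are collected in \S\ref{sec:background}. In \S\ref{sec:chains} we introduce chains of mapping classes, which replace continued fraction expansions. In \S\ref{sec:closure} we prove the formula for $\sys_+$ and Theorem \ref{thm:closure}. Theorem \ref{thm:disc} and its corollaries are proved in \S\ref{sec:disc}. The construction of the paths used there is postponed to Appendix \ref{app}.

\section{Background: the curve graph and Kleinian surface groups}\label{sec:background}

\subsection{The curve graph}

Let $\Ga$ be the mapping class group of $S$ and $(\cC,d)$ its curve graph. It is Gromov hyperbolic, and the elements of $\Ga$ with positive translation length are the pseudo-Anosov classes \cite{MM1}. Its boundary $\partial\cC$ is the space of ending laminations \cite{Kl}. We fix a non-separating curve $\al$ as base point.

We write $(x|y)_w$ for the Gromov product, and omit the subscript when $w=\al$. It is extended to $\overline\cC=\cC\cup\partial\cC$ as the infimum of lower limits along converging sequences. Fix $\de\geq1$ such that
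\begin{align}
(x|z)_w&\geq\min\{(x|y)_w,(y|z)_w\}-\de &&(x,y,z\in\overline\cC),\label{eq:H1}\\
(x|z)_y+(y|z)_x&\geq d(x,y)-\de&&(x,y\in\cC,\ z\in\overline\cC).\label{eq:H2}
\end{align}
When $z\in\cC$, the left side of \eqref{eq:H2} equals $d(x,y)$. The product is $1$-Lipschitz in each argument lying in $\cC$, including the base point. A geodesic from $x$ to $y$ stays at distance at least $(x|y)_w$ from $w$.

\begin{thm}[Gabai \cite{Ga}]\label{thm:gabai}
The space $\partial\cC$ is connected, locally path connected and cyclic. In particular, it is path connected, and so is the complement of any point.
\end{thm}

\subsection{Subsurface projections}

We follow \cite{MM2}. A \emph{subsurface} is a proper, connected, essential subsurface of $S$, possibly an annulus but not a pair of pants. We write $d_Y(x,y)$ for the diameter of the union of the projections of $x$ and $y$ to the curve graph of $Y$. A curve \emph{cuts} $Y$ if its projection is non-empty.

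Fix a complete clean marking $\mu$ having $\al$ as a base curve. Its projections are non-empty and have uniformly bounded diameter. For each $s\in\Ga$ we have $\sup_Yd_Y(\mu,s\mu)<\infty$. The Bounded Geodesic Image Theorem \cite[Theorem 3.1]{MM2} gives a constant $C_0$ with the following property.

\smallskip
\noindent(BGI) \emph{If all the vertices of a geodesic from $x$ to $y$ cut $Y$, then $d_Y(x,y)\leq C_0$. If this happens for a sequence of curves $y$ converging to $\la\in\partial\cC$, then $d_Y(x,\la)\leq C_0$.}
\smallskip

Let $Y_\al$ be the annulus around $\al$ and let $W$ be the complement of $\al$. We write $\tw(x,y)$ for the signed twisting number around $\al$. Up to a bounded error, it is additive and its absolute value is $d_{Y_\al}(x,y)$.

\subsection{Kleinian surface groups}

The next statement combines Thurston's work \cite{Th}, the Ending Lamination Theorem \cite{Mi3,BCM}, the continuity theorem \cite[Theorem 6.5]{LS1}, and strong convergence \cite{Ca}.

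\begin{thm}\label{thm:ELT}
Marked doubly degenerate manifolds correspond bijectively to pairs of distinct points $\la_-,\la_+\in\partial\cC$. The holonomy of the manifold $M(\la_-,\la_+)$ depends continuously on the pair, and an algebraically convergent sequence of such holonomies with doubly degenerate limit converges strongly. Curves tending to $\la_\pm$ have geodesic representatives exiting the corresponding end. If $\la_\pm$ are the fixed points of a pseudo-Anosov class, then $M(\la_-,\la_+)$ is the infinite cyclic cover of its mapping torus.
\end{thm}

\begin{thm}[\cite{Mi2,Mi3,BCM}; see also {\cite[\S2]{BBCM}}]\label{thm:short}
Let $M=M(\la_-,\la_+)$.
\begin{enumerate}
\item For every $\ep>0$ there is $K=K(\ep,S)$ such that $\sys(M)\geq\ep$ implies $d_Y(\la_-,\la_+)\leq K$ for all $Y$.
\item For every $K$ there is $\ep=\ep(K,S)>0$ such that each primitive closed geodesic of $M$ shorter than $\ep$ is homotopic to a boundary component of a subsurface $Y$ with $d_Y(\la_-,\la_+)>K$.
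\end{enumerate}
\end{thm}

We also need the estimate of complex lengths, in the following special case.

\begin{thm}[\cite{Mi3,BCM}]\label{thm:length}
Let $g=2$. For every $K$ there is $C$ with the following property. Suppose that $d_Y(\la_-,\la_+)\leq K$ for all $Y\neq Y_\al,W$ and that $d_W(\la_-,\la_+)\geq C$. Then, for a suitable sign convention for $\tw$, the complex length $L$ of $\al$ in $M(\la_-,\la_+)$ satisfies
$$
d_{\HH^2}\Big(\frac{2\pi i}{L},\ \tw(\la_-,\la_+)+i\,d_W(\la_-,\la_+)\Big)\leq C.
$$
\end{thm}

Let us indicate how this is read from the sources. Since $d_W$ is large, $W$ supports a geodesic of the hierarchy of $(\la_-,\la_+)$, and $\al$ is a vertex of the hierarchy. By the Length Bound Theorem of \cite{BCM} and \cite[Theorem 9.1]{Mi3}, the point $2\pi i/L$ is at bounded hyperbolic distance from Minsky's coefficient $\omega_H(\al)$. The real part of $\omega_H(\al)$ is $\tw(\la_-,\la_+)+O(1)$. Its imaginary part is comparable to $1$ plus the total length of the geodesics of the hierarchy supported on non-annular subsurfaces bounded by $\al$. The geodesic supported on $Y$ has length $d_Y(\la_-,\la_+)+O(1)$. In genus two, the relevant domains other than $W$ are complementary domains of the simplices of the geodesic in $W$, or of its initial and terminal markings. So there are $O(d_W)$ of them, each contributing $O(K+1)$, and the imaginary part is comparable to $d_W$.

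\section{Chains of mapping classes}\label{sec:chains}

The local-to-global principle below is standard; compare the chains of \cite{Go}. We include the proof because we need its consequence for subsurface projections.

\begin{defi}
Let $A\geq 0$. A finite or infinite sequence $(x_i)$ in $\cC$ is an \emph{$A$-chain} if for all $i$
$$
(x_{i-1}|x_{i+1})_{x_i}\leq A\qquad\text{and}\qquad d(x_i,x_{i+1})\geq2A+10\de.
$$
A point $z\in\overline\cC$ is \emph{ahead of} $x_i$ if $(x_{i-1}|z)_{x_i}\leq A+\de$, and \emph{behind} $x_i$ if $(x_{i+1}|z)_{x_i}\leq A+\de$. A sequence $(g_i)$ in $\Ga$ is an $A$-chain if $x_i:=g_i\al$ is one. Its \emph{steps} are the elements $g_{i-1}^{-1}g_i$.
\end{defi}

\begin{lem}\label{lem:chain}
Let $(x_i)$ be an $A$-chain. The following statements hold whenever the indices are in range, and so do their mirror images.
\begin{enumerate}
\item Every $z$ is ahead of $x_i$ or behind $x_i$. If $z$ is ahead of $x_{i+1}$, then it is ahead of $x_i$.
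\item If $y$ is behind $x_i$ and $z$ is ahead of $x_{i+1}$, then $(y|z)_{x_i}\leq A+2\de$.
\item If $n\geq0$ and $z$ is ahead of $x_{n+1}$, then $(x_n|z)_{x_0}\geq n-A-3\de$. A chain which is infinite to the right converges to a point $\la_+\in\partial\cC$, which is ahead of every $x_i$.
\item Suppose that the chain converges to $\la_+$, and that a boundary curve $v$ of a subsurface $Y$ is behind $x_i$. Then $d_Y(x_{i+1},\la_+)\leq C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim of (1) follows from \eqref{eq:H1}. If $z$ is ahead of $x_{i+1}$, then \eqref{eq:H2} gives
\begin{equation}\label{eq:far}
(x_{i+1}|z)_{x_i}\geq A+8\de.
\end{equation}
So $z$ is not behind $x_i$, which proves the second claim. Part (2) follows from \eqref{eq:far} and \eqref{eq:H1}.

The point $x_n$ is both ahead of and behind itself. Hence it is ahead of $x_i$ for $i\leq n$ and behind $x_i$ for $i\geq n$. In particular, for $n\geq0$,
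$$
d(x_0,x_{n+1})=d(x_0,x_n)+d(x_n,x_{n+1})-2(x_0|x_{n+1})_{x_n}\geq d(x_0,x_n)+1,
$$
so $d(x_0,x_n)\geq n$. If $z$ is ahead of $x_{n+1}$, then $(x_0|z)_{x_n}\leq A+2\de$ by (2), and \eqref{eq:H2} gives the inequality in (3). Taking $z=x_m$ with $m>n$ shows that the chain converges. Being ahead of $x_i$ passes to the limit, by our definition of the product at infinity.

For (4), we have $d(v,x_{i+1})\geq(v|x_i)_{x_{i+1}}\geq A+9\de$. Moreover $v$ is behind $x_{i+1}$, so (2) gives $(v|x_n)_{x_{i+1}}\leq A+2\de$ for $n\geq i+2$. Therefore $(x_{i+1}|x_n)_v\geq7\de$. Every vertex of a geodesic from $x_{i+1}$ to $x_n$ thus crosses $v$, and so cuts $Y$. We conclude by (BGI).
\end{proof}

By (2), the endpoints $\la_-,\la_+$ of a bi-infinite chain are distinct. By (3) and \eqref{eq:H1},
\begin{equation}\label{eq:close}
(z|z')_{x_0}\geq n-A-4\de\quad\text{whenever $z$ and $z'$ are ahead of $x_{n+1}$.}
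\end{equation}

\begin{lem}\label{lem:proj}
Let $(g_i)_{i\in\ZZ}$ be an $A$-chain in $\Ga$ with endpoints $\la_\pm$. For every subsurface $Y$ there is $k\in\ZZ$ such that
$$
d_Y(\la_-,\la_+)\leq2C_0+\sum_{i=k}^{k+2}d_Y(g_{i-1}\mu,g_i\mu).
$$
\end{lem}

\begin{proof}
Let $v$ be a boundary curve of $Y$. By Lemma \ref{lem:chain}(3) and its mirror image, $v$ is neither ahead of all the $x_i$ nor behind all of them. By (1), there is then a largest $k$ such that $v$ is ahead of $x_k$, and $v$ is behind $x_{k+1}$. By (4), both $d_Y(x_{k+2},\la_+)$ and $d_Y(x_{k-1},\la_-)$ are at most $C_0$. Since $x_i$ is a curve of $g_i\mu$, the triangle inequality concludes.
\end{proof}

\section{Closure of the spectrum and density of periodic values}\label{sec:closure}

\subsection{The subshift}

Fix $A$ and a finite set $F\subset\Ga$. Let $\Omega=\Omega(A,F)$ be the set of sequences $\bs=(s_i)\in F^\ZZ$ which are the steps of an $A$-chain $(g_i)$, normalized by $g_0=1$. The conditions involve only two consecutive letters, so $\Omega$ is a subshift of finite type. We denote the shift by $\sigma$.

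Let $M_\bs$ be the manifold associated with the endpoints of the chain, and let $\ell_\bs$ be its length function on free homotopy classes of loops. We have $\ell_{\sigma^i\bs}(b)=\ell_\bs(g_ib)$. By \eqref{eq:close} and Theorem \ref{thm:ELT}, the holonomy of $M_\bs$ is continuous in $\bs$. By Lemma \ref{lem:proj} and Theorem \ref{thm:short}(2), the systole of $M_\bs$ has a positive lower bound on $\Omega$.

\begin{lem}\label{lem:coding}
For every $\ep>0$ there are $A$ and $F$ such that each doubly degenerate $M$ with $\sys(M)\geq\ep$ is, up to a change of marking, of the form $M_\bs$ with $\bs\in\Omega(A,F)$.
\end{lem}

\begin{proof}
All constants depend only on $\ep$ and $S$. By Theorem \ref{thm:short}(1), the subsurface projections of the ending laminations $\la_\pm$ of $M$ are bounded. By Rafi's theorem \cite{Ra}, a Teichm\"uller geodesic $X(t)$ directed by $\la_\pm$ stays over a fixed compact subset of moduli space. Hence its image in $\cC$ is a uniform parametrized quasigeodesic \cite{MM1,Ham}, with endpoints $\la_\pm$ \cite{Kl}.

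Fix a point $X_0$ of Teichm\"uller space and $\tau>0$. Choose $g_i\in\Ga$ such that $g_iX_0$ is at bounded distance from $X(i\tau)$. By stability of quasigeodesics, the products $(x_{i-1}|x_{i+1})_{x_i}$ are bounded by some $A$ independent of $\tau$. For $\tau$ large we have $d(x_i,x_{i+1})\geq2A+10\de$. With $\tau$ fixed, the steps lie in a finite set, by proper discontinuity. Finally, translate the chain by $g_0^{-1}$.
\end{proof}

\subsection{A formula for the systole}

\begin{prop}\label{prop:formula}
There is a continuous function $h:\Omega\to(0,+\infty)$ such that, for all $\bs\in\Omega$,
$$
\sys(M_\bs)=\inf_{i\in\ZZ}h(\sigma^i\bs)\qquad\text{and}\qquad\sys_+(M_\bs)=\liminf_{i\to+\infty}h(\sigma^i\bs).
$$
\end{prop}

\begin{proof}
In this proof, bounds are uniform on $\Omega$. Since the systole is bounded below, an essential loop of bounded length stays at bounded distance from its geodesic representative.

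Fix a metric on $S$ and diffeomorphisms representing the elements of $F$. By compactness of $\Omega$, the markings can be represented by uniformly Lipschitz maps $f_\bs:S\to M_\bs$. Given $\bs$, consider the homotopic maps $f_i:=f_{\sigma^i\bs}\circ g_i^{-1}:S\to M_\bs$. The set $f_i(S)$ has bounded diameter and lies at bounded distance from the geodesic $g_i\al$. Hence it exits the corresponding end as $i\to\pm\infty$.

The maps $f_i\circ g_i$ and $f_{i+1}\circ g_i$ are uniformly Lipschitz. Their equivariant lifts therefore send a base point within bounded distance of the axes of two fixed non-commuting elements of $\pi_1(S)$. By compactness of $\Omega$, the set of such points of $\HH^3$ has bounded diameter. So the straight homotopy from $f_i$ to $f_{i+1}$ has bounded tracks. Concatenating these homotopies gives a proper homotopy equivalence $S\times\RR\to M_\bs$ which respects the ends. It has degree $\pm1$, so it is onto. Thus every point of $M_\bs$ lies at bounded distance from some $f_i(S)$.

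Set $R:=\max_\Omega\ell_\bs(\al)$. It follows that every closed geodesic of $M_\bs$ of length at most $R$ has the form $g_ib$, where $b\in\pi_1(S)$ moves the base point given by $f_{\sigma^i\bs}$ by a bounded amount.

We claim that only finitely many $b$ arise, as $\bs$ and $i$ vary. Otherwise, after normalizing base points and extracting, we get holonomies $\rho_n\to\rho$ of points of $\Omega$ and distinct elements $b_n$ such that $\rho_n(b_n)$ converges. By strong convergence, the limit is $\rho(b)$ for some $b$. Then $\rho_n(b^{-1}b_n)\to1$, which contradicts the lower bound on the systole.

Let $B$ be this finite set of classes, together with $\al$, and put $h(\bs):=\min_{b\in B}\ell_\bs(b)\leq R$. The first formula follows. For $b\in B$, the geodesic $g_ib$ is at bounded distance from $f_i(S)$. So a sequence of such geodesics exits the positive end exactly when $i\to+\infty$, which gives the second formula.
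\end{proof}

\subsection{Proof of Theorem \ref{thm:closure}}

Let $\cL_\Omega$ be the set of values $\liminf_{i\to+\infty}h(\sigma^i\bs)$ for $\bs\in\Omega$. Let $\cP_\Omega$ be the set of minima of $h$ along periodic orbits. The following lemma is the argument of \cite{CF,HMU}.

\begin{lem}\label{lem:sft}
We have $\cL_\Omega=\overline{\cP_\Omega}$.
\end{lem}

\begin{proof}
Let $a=\liminf_{i\to+\infty} h(\sigma^i\bs)$. Choose $n_k\to+\infty$, with $n_{k+1}-n_k\to\infty$, such that $\sigma^{n_k}\bs$ converges and $h(\sigma^{n_k}\bs)\to a$. Repeat periodically the block of $\bs$ between $n_k$ and $n_{k+1}$. For large $k$ this gives a point of $\Omega$. Its shifts agree with the points $\sigma^i\bs$, $n_k\leq i<n_{k+1}$, on central windows whose size tends to infinity with $k$. By uniform continuity of $h$, its periodic value tends to $a$.

Conversely, let $\bs^k$ be periodic points, with $h$ minimal at $\bs^k$ along the orbit and $h(\bs^k)\to a$. We may assume that $\bs^k$ converges. Choose periods $q_k\to\infty$ of $\bs^k$. Concatenate the blocks $(s^k_1,\dots,s^k_{q_k})$ for $k\geq k_0$, and extend periodically to the left. For large $k_0$ this gives a point of $\Omega$. Along the $k$-th block, its shifts agree with those of $\bs^k$ on central windows whose size tends to infinity. So its lower limit is $a$.
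\end{proof}

If $\bs$ has period $q$, then $g_q$ translates the chain. It is therefore pseudo-Anosov, and $M_\bs$ is periodic. So Proposition \ref{prop:formula} gives $\cP_\Omega\subset\cP(S)$ and $\cL_\Omega\subset\cL(S)$. By Lemma \ref{lem:coding}, each point of $\cL(S)$ lies in some $\cL_\Omega$, and hence in the closure of $\cP(S)$.

Conversely, let $M_n$ be periodic, with $\sys(M_n)\to a>0$. By periodicity, $\sys(M_n)=\sys_+(M_n)$. By Lemma \ref{lem:coding}, all these values lie in a single $\cL_\Omega$, which is closed. Thus $a\in\cL(S)$. \qed

\section{Hall's disc}\label{sec:disc}

Up to \S\ref{ss:end}, the genus of $S$ is two.

\subsection{Paths of chains}\label{ss:paths}

Fix pseudo-Anosov classes $\psi_1,\psi_2,\psi_3$ with six distinct fixed points $p_a^\pm$, and write $p_a:=p_a^+$ for the attracting ones. There is a constant $A_1$ such that $(x|y)\leq A_1$ whenever $x$ and $y$ belong to two different sets among the six sets
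$$
\{\psi_a^{\pm n}\al\ ;\ n\geq0\}\cup\{p_a^\pm\}.
$$
The following proposition is proved in Appendix \ref{app}.

\begin{prop}\label{prop:paths}
For every finite set $\Sigma_0\subset\Ga$ there are $A\geq A_1+\de$ and a finite set $F\subset\Ga$ with the following property. For each $s\in\Sigma_0$ there is a continuous path $\gamma_s:[0,1]\to\partial\cC$ from $p_1$ to $sp_1$, every point of which is the limit of an $A$-chain $(g_n)_{n\geq0}$ with $g_0=1$ and steps in $F$.
\end{prop}

Let $T$ be the Dehn twist around $\al$, in the direction for which $\tw(\mu,T^j\mu)=j+O(1)$. Let $P\in\Ga$ be supported on $W$ and pseudo-Anosov on $W$. Both fix $\al$, and $T$ acts trivially on the curve graph of $W$. By \cite{MM1}, $d_W(\mu,P^{-k}\mu)$ is comparable to $k$ for large $k$. By additivity, $\tw(\mu,P^{-k}\mu)=O(k)$ for $k\geq1$.

\begin{lem}\label{lem:TP}
The numbers $d_Y(\mu,T^j\mu)$ and $d_Y(\mu,P^j\mu)$ are bounded, uniformly in $j\in\ZZ$ and in $Y\neq Y_\al,W$.
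\end{lem}

\begin{proof}
The twist $T$ fixes every curve of $\mu$ except the transversal to $\al$, and one of the fixed curves cuts $Y$. This settles the case of $T$. The same argument applies to $P$ if $\al$ cuts $Y$.

Otherwise $Y$ is a proper subsurface of $W$. Let $\beta\neq\al$ be a base curve of $\mu$. Since $P$ has positive translation length on the curve graph of $W$, there is $m$ such that $(P^{mi}\beta)_{i\in\ZZ}$ is a chain in that graph. The proofs of \S\ref{sec:chains} apply in this graph, and they bound $d_Y(\mu,P^j\mu)$ by a constant plus a bounded number of terms $d_Y(P^{i-1}\mu,P^i\mu)$. These terms are uniformly bounded.
\end{proof}

Apply Proposition \ref{prop:paths} with $\Sigma_0=\{T,P^{-1}\}$. Choose $N$ such that the elements $c_a:=\psi_a^N$ move $\al$ by at least $2A+10\de$. Enlarge $F$ so that it is symmetric and contains $c_1,c_2,c_3$. Let $K_F$ be a bound for $d_Y(\mu,s\mu)$, over all $Y$ and all $s\in F$.

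\subsection{A two-parameter family}\label{ss:family}

For $x\in\RR$ and $y\geq0$, put $j=\lfloor x\rfloor$ and $k=\lfloor y\rfloor$, and set
$$
\la_+(x):=T^j\gamma_T(x-j),\qquad\la_-(y):=P^{-k}\gamma_{P^{-1}}(y-k).
$$
Both maps are continuous, because $\gamma_s$ joins $p_1$ to $sp_1$. Let $s_1,s_2,\dots$ and $s'_1,s'_2,\dots$ be the steps of chains given by Proposition \ref{prop:paths} for $\gamma_T(x-j)$ and $\gamma_{P^{-1}}(y-k)$ respectively. Set $g_0:=1$ and, for $n\geq1$,
\begin{equation}\label{eq:family}
g_n:=T^js_1\cdots s_n,\qquad g_{-n}:=P^{-k}s'_1\cdots s'_n.
\end{equation}

\begin{lem}\label{lem:family}
There are constants $y_0$, $K$ and $C_1$ such that the following holds for all $x\in\RR$ and $y\geq y_0$.
\begin{enumerate}
\item The sequence \eqref{eq:family} is an $A$-chain with endpoints $\la_-(y)$ and $\la_+(x)$.
\item We have $d_Y(\la_-(y),\la_+(x))\leq K$ for all $Y\neq Y_\al,W$.
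\item Let $L(x,y)$ be the complex length of $\al$ in $M(\la_-(y),\la_+(x))$. The function $\omega(x,y):=2\pi i/L(x,y)$ is continuous, and
$$
y/C_1\leq\im\omega(x,y)\leq C_1y,\qquad|\re\omega(x,y)-x|\leq C_1y.
$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $T$ and $P$ fix $\al$, only the Gromov product at $x_0=\al$ has to be checked. The curves $x_{-1}$ and $x_1$ cut $W$, and
$$
d_W(x_{-1},x_1)=d_W(P^{-k}s_1'\al,s_1\al).
$$
As $F$ is finite, this exceeds $C_0$ once $k$ is large, independently of $j$. The only curve that does not cut $W$ is $\al$. By (BGI), a geodesic from $x_{-1}$ to $x_1$ passes through $\al$, so $(x_{-1}|x_1)=0$.

(2) For $i\neq0,1$ we have $d_Y(g_{i-1}\mu,g_i\mu)\leq K_F$ for all $Y$. For $i=1$ we have
$$
d_Y(\mu,g_1\mu)\leq d_Y(\mu,T^j\mu)+K_F,
$$
and similarly for $i=0$ with $P^{-k}$. By Lemma \ref{lem:TP}, there is $K_1\geq K_F$, independent of $x$ and $y$, such that
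\begin{equation}\label{eq:steps}
d_Y(g_{i-1}\mu,g_i\mu)\leq K_1\quad\text{unless $i\in\{0,1\}$ and $Y\in\{Y_\al,W\}$.}
\end{equation}
Lemma \ref{lem:proj} gives (2) with $K:=2C_0+3K_1$.

(3) Let $\la$ be a point of $\gamma_T$ or of $\gamma_{P^{-1}}$, and let $Y\in\{Y_\al,W\}$. In the one-sided chain converging to $\la$, the curve $\al=x_0$ is behind $x_1$. So Lemma \ref{lem:chain}(4) gives $d_Y(\mu,\la)\leq C_0+2K_F$. Since $T$ and $P$ preserve $Y$, it follows that
\begin{align*}
d_W(\la_-(y),\la_+(x))&=d_W(P^{-k}\mu,\mu)+O(1),\\
\tw(\la_-(y),\la_+(x))&=\tw(P^{-k}\mu,\mu)+\tw(\mu,T^j\mu)+O(1).
\end{align*}
For $y_0$ large, the first quantity is comparable to $y$ and the second is $x+O(y)$. The inequalities now follow from (2) and Theorem \ref{thm:length}.

Increase $y_0$ so that $y_0\geq3C_1$. Then $|L(x,y)|\leq2\pi/3$, so the rotation angle stays away from $\pm\pi$. Continuity follows from Theorem \ref{thm:ELT}.
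\end{proof}

Let $\ep_1:=\ep(K,S)$ be given by Theorem \ref{thm:short}(2). Fix $c>0$ such that
$$
c<\ep_1\qquad\text{and}\qquad2\pi/c>C_1y_0.
$$

\begin{prop}\label{prop:exact}
For every $L\in\DD(c)$ there are $x\in\RR$ and $y\geq y_0$ with $L(x,y)=L$. In the corresponding manifold, every primitive closed geodesic other than $\al$ has length at least $\ep_1>\re L$.
\end{prop}

\begin{proof}
Write $2\pi i/L=u+iv$, so that $v>C_1y_0$. Set $X:=2C_1^2v+1$ and consider the rectangle
$$
[u-X,u+X]\times[y_0,2C_1v].
$$
By Lemma \ref{lem:family}(3), we have $\im\omega<v$ on its bottom side and $\im\omega>v$ on its top side. Likewise $\re\omega<u$ on its left side and $\re\omega>u$ on its right side. By the Poincar\'e--Miranda theorem, $\omega=u+iv$ at some point of the rectangle.

The boundary components of $Y_\al$ and $W$ are all homotopic to $\al$. So the second claim follows from Lemma \ref{lem:family}(2) and Theorem \ref{thm:short}(2), together with $\re L\leq c$.
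\end{proof}

\subsection{Closing up the chain}

\begin{prop}\label{prop:closing}
For every $L\in\DD(c)$ there are pseudo-Anosov classes $\varphi_n$ whose periodic manifolds $M_n$ have the following properties. The complex length of $\al$ in $M_n$ tends to $L$. Every primitive closed geodesic of $M_n$ other than the curves $\varphi_n^m\al$, $m\in\ZZ$, has length at least $\ep_1$.
\end{prop}

\begin{proof}
Take $(x,y)$ from Proposition \ref{prop:exact}, and consider the chain \eqref{eq:family}. Let $n\geq2$. For $a\neq b$ we have $(c_a\al|c_b\al)\leq A_1$ and $(c_a^{-1}\al|c_b^{-1}\al)\leq A_1$. Since $A\geq A_1+\de$, by \eqref{eq:H1} each of the two conditions
$$
(s_n^{-1}\al\,|\,c_a\al)\leq A,\qquad(c_a^{-1}\al\,|\,(s_n')^{-1}\al)\leq A
$$
fails for at most one $a\in\{1,2,3\}$. Choose $a$ satisfying both, and put $\varphi_n:=g_nc_ag_{-n}^{-1}$. Define $(\tilde g_i)_{i\in\ZZ}$ by
$$
\tilde g_i=g_i\ \text{ for }|i|\leq n,\qquad\tilde g_{i+2n+1}=\varphi_n\tilde g_i\ \text{ for all }i.
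$$
The steps around the junction are $s_n$, $c_a$ and $(s_n')^{-1}$. So the two conditions say exactly that $(\tilde g_i)$ is an $A$-chain. It is translated by $\varphi_n$, which is therefore pseudo-Anosov and fixes its endpoints $\la^n_\pm$.

By \eqref{eq:close} and its mirror image, $\la^n_-\to\la_-(y)$ and $\la^n_+\to\la_+(x)$. Hence the complex length of $\al$ in $M_n=M(\la^n_-,\la^n_+)$ tends to $L$.

Suppose that $Y$ is not the image of $Y_\al$ or $W$ under a power of $\varphi_n$. By \eqref{eq:steps}, periodicity and $c_a\in F$, we have $d_Y(\tilde g_{i-1}\mu,\tilde g_i\mu)\leq K_1$ for all $i$. So $d_Y(\la_-^n,\la_+^n)\leq K$ by Lemma \ref{lem:proj}. Theorem \ref{thm:short}(2) concludes.
\end{proof}

\subsection{End of the proof}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Let $g\geq2$. Algebraic intersection with $\al$, taken modulo $g-1$, defines a connected cyclic cover $S_g\to S_2$ to which $\al$ lifts homeomorphically.

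Let $M$ be given by Proposition \ref{prop:exact}, and let $\widetilde M\cong S_g\times\RR$ be the corresponding cover. It is doubly degenerate, and it contains a geodesic of complex length $L$. A closed geodesic of $\widetilde M$ of length at most $\re L$ must project to $\al$, traversed once. This proves (1).

Now let $M_n$ be given by Proposition \ref{prop:closing}, and let $L_n$ be the complex length of $\al$ in $M_n$. All the curves $\varphi_n^m\al$ have complex length $L_n$, and $\re L_n<\ep_1$ for large $n$. As above, the shortest geodesics of the cover $\widetilde M_n$ exist and all have complex length $L_n$.

Some power of $\varphi_n$ lifts to $S_g$. So $\widetilde M_n$ is periodic: it is the infinite cyclic cover of a closed bundle $N$ with fiber $S_g$. In the $m$-fold cyclic cover of $N$, a loop which does not lift to $\widetilde M_n$ projects to a loop of $N$ winding at least $m$ times around the base circle. Its length is therefore at least $m$ times a constant depending on $N$. For $m$ large, this cover $N_n$ has the same shortest complex length as $\widetilde M_n$. This proves (2).
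\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:bundles} and \ref{cor:ray}]
The disc $\DD(c)$ contains $(0,c]$, and a bundle with fiber $S_2$ has Heegaard genus at most $5$. This gives Corollary \ref{cor:bundles}. The manifolds $\widetilde M_n$ show that $(0,c]$ lies in the closure of $\cP(S_g)$. So Corollary \ref{cor:ray} follows from Theorem \ref{thm:closure}.
\end{proof}

\appendix

\section{Construction of the paths}\label{app}

Here we prove Proposition \ref{prop:paths}, with the notation of \S\ref{ss:paths}. Gabai's theorem provides paths, but no bound on their subsurface projections. We use finitely many of these paths as templates for a subdivision rule. Since the rule is finite, so is the set of steps.

\subsection{Avoiding a direction}

\begin{lem}\label{lem:avoid}
Let $p,q\in\partial\cC$ and $A_2\geq0$. There are finitely many paths from $p$ to $q$ in $\partial\cC$, and a constant $B$, with the following property. If $\xi\in\cC$ satisfies $(\xi|p)\leq A_2$ and $(\xi|q)\leq A_2$, then one of these paths consists of points $z$ with $(\xi|z)\leq B$.
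\end{lem}

\begin{proof}
Let $J_0$ be a path from $p$ to $q$. Let $Z$ be the closure of the set of $z\in J_0$ such that $(z|p)$ and $(z|q)$ are at most $A_2+\de$. It is compact and contains neither $p$ nor $q$.

For $z\in Z$, Theorem \ref{thm:gabai} gives a path $J_z$ from $p$ to $q$ which misses $z$. By compactness, $(z|\cdot)$ is bounded on $J_z$ by some $B_z$. Finitely many of the neighborhoods $U_z:=\{w\ ;\ (w|z)>B_z+2\de\}$ cover $Z$. Take the corresponding paths $J_z$, together with $J_0$. Take $B$ larger than $A_2+\de$ and than the corresponding numbers $B_z+2\de$.

Suppose that $(\xi|w)>B$ for some $w\in J_0$. By \eqref{eq:H1} we have $w\in Z$, so $w$ lies in one of the chosen sets $U_z$. Then $(\xi|z)>B_z+\de$. Applying \eqref{eq:H1} again, we get $(\xi|\cdot)\leq B_z+\de\leq B$ on $J_z$.
\end{proof}

\subsection{Lifting paths to the group}

\begin{lem}\label{lem:lift}
There are a finite set $\Sigma\subset\Ga$ containing $\Sigma_0\cup\{1\}$, and a constant $r$, such that $d(\al,s\al)\leq r$ for $s\in\Sigma$ and the following holds. For all $f,f'\in\Ga$ and every edge path from $f\al$ to $f'\al$, there is a sequence $f=h_0,\dots,h_m=f'$ such that each $h_k^{-1}h_{k+1}$ lies in $\Sigma$ and each $h_k\al$ lies within distance $r$ of the path.
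\end{lem}

\begin{proof}
The group $\Ga$ has finitely many orbits of vertices and of edges in $\cC$, and its vertex stabilizers are finitely generated. Choose representatives $v_a$ of the vertex orbits, one of them being $\al$. Choose representatives $(v_a,tv_b)$ of the orbits of oriented edges. Let $\Sigma$ consist of $\Sigma_0\cup\{1\}$, the elements $t$, and finite symmetric generating sets of the stabilizers of the $v_a$. Let $r$ bound the numbers $d(\al,v_a)$ and $d(\al,s\al)$, $s\in\Sigma$.

Suppose that $hv_a$ is a vertex of the path. The next edge is $hu(v_a,tv_b)$, for a representative edge $(v_a,tv_b)$ and some $u$ fixing $v_a$. Pass from $h$ to $hu$ using generators of the stabilizer, and then to $hut$. At the last vertex, reach $f'$ using generators of the stabilizer of $\al$. Each element met in this way sends some $v_a$ into the path.
\end{proof}

\subsection{The subdivision rule}

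Set $A_2:=A_1+\de+2r$. A \emph{type} is a triple $(a,s,b)\in\{1,2\}\times\Sigma\times\{1,2\}$. For each type, apply Lemma \ref{lem:avoid} to $p_a$, $sp_b$ and $A_2$, and call the resulting paths the \emph{templates} of the type. Let $B$ be a constant which works for all types. Set
$$
A:=\max\{A_2,B+\de\},\qquad D:=2A+10\de.
$$

\begin{lem}\label{lem:refine}
For each template $J$ of type $(a,s,b)$ there are $h_0,\dots,h_m\in\Ga$ and $a_0,\dots,a_m\in\{1,2\}$, with $m\geq2$, such that:
\begin{enumerate}
\item $h_0p_{a_0}=p_a$, $h_mp_{a_m}=sp_b$, and $h_k^{-1}h_{k+1}\in\Sigma$ for $k<m$;
\item for each $k$ there is $z\in J$ with $(h_k\al|z)\geq D$;
\item $(h_k^{-1}\al|p_{a_k})\leq A_1+\de+r$ for each $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $D':=D+3\de+r$. By uniform continuity there are points $p_a=z_0,\dots,z_l=sp_b$ on $J$, with $l\geq 1$ and $(z_i|z_{i+1})\geq D'$. Choose $f_i\in\Ga$ with $(f_i\al|z_i)\geq D'$. We take $f_0=\psi_a^n$ and $f_l=s\psi_b^n$, with $n$ large.

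By \eqref{eq:H1} we have $(f_i\al|f_{i+1}\al)\geq D'-2\de$. Every vertex $w$ of a geodesic between these two curves satisfies $(w|f_i\al)\geq D'-2\de$, and hence $(w|z_i)\geq D'-3\de$. Lift these geodesics by Lemma \ref{lem:lift} and concatenate the lifts, repeating a term if necessary so that $m\geq2$. The resulting sequence $(h_k)$ satisfies (2).

Put $a_0:=a$ and $a_m:=b$, so that (1) holds. Then (3) holds for $k=0$ and $k=m$, by the definition of $A_1$ and because
$$
d(h_m^{-1}\al,\psi_b^{-n}\al)=d(s^{-1}\al,\al)\leq r.
$$
For the other $k$, since $(p_1|p_2)\leq A_1$, inequality \eqref{eq:H1} gives $a_k\in\{1,2\}$ with $(h_k^{-1}\al|p_{a_k})\leq A_1+\de$.
\end{proof}

Fix such data for each template, and let $F$ be the finite set of all the elements $h_k$ that occur.

\subsection{Proof of Proposition \ref{prop:paths}}

We construct successively finer partitions of $[0,1]$ into closed intervals. Each interval of level $n$ carries a type $(a,s,b)$ and an $A$-chain $1=g_0,\dots,g_n$ with steps in $F$. Its left and right endpoints are labelled by the laminations $g_np_a$ and $g_nsp_b$. For $n\geq1$ we require that $\xi:=g_n^{-1}g_{n-1}\al$ satisfy
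\begin{equation}\label{eq:inv}
(\xi|p_a)\leq A_2\qquad\text{and}\qquad(\xi|sp_b)\leq A_2.
\end{equation}
In particular, both labels are ahead of $x_n=g_n\al$. At level $0$ we take the interval $[0,1]$ with type $(1,s,1)$, where $s\in\Sigma_0$ is the given element.

Consider an interval of level $n$. By \eqref{eq:inv}, its type has a template $J$ on which $(\xi|\cdot)\leq B$. If $n=0$, take any template. Let $(h_k,a_k)_{0\leq k\leq m}$ be the data attached to $J$, and cut the interval into $m$ equal parts. For $0\leq k<m$, give the $k$-th part
$$
\text{the element }\ g_{n+1}:=g_nh_k\qquad\text{and the type }\ (a_k,\,h_k^{-1}h_{k+1},\,a_{k+1}).
$$
By Lemma \ref{lem:refine}(1), adjacent parts give the same label to their common endpoint, and the old labels are preserved.

We check that the extended sequence is an $A$-chain. By Lemma \ref{lem:refine}(2), there is $z\in J$ with $(h_k\al|z)\geq D$. Hence $d(x_n,x_{n+1})=d(\al,h_k\al)\geq D$. If $n\geq1$, then $(\xi|z)\leq B$ and $D>B+\de$, so \eqref{eq:H1} gives
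$$
(x_{n-1}|x_{n+1})_{x_n}=(\xi|h_k\al)\leq B+\de\leq A.
$$

We check \eqref{eq:inv} for the new interval, where $\xi$ is replaced by $h_k^{-1}\al$. The first inequality is Lemma \ref{lem:refine}(3). For the second, we move the base point from $h_k\al$ to $h_{k+1}\al$:
$$
(h_k^{-1}\al\,|\,h_k^{-1}h_{k+1}p_{a_{k+1}})=(\al\,|\,h_{k+1}p_{a_{k+1}})_{h_k\al}\leq(h_{k+1}^{-1}\al\,|\,p_{a_{k+1}})+r\leq A_2.
$$
This completes the induction.

For $t\in[0,1]$, a nested sequence of intervals containing $t$ gives an infinite $A$-chain with steps in $F$. Let $\gamma_s(t)$ be its limit. If $t$ is an endpoint of some interval, then its label is ahead of $x_n$ for all large $n$. By \eqref{eq:close}, the limit equals this label, whichever nested sequence is used. Otherwise the nested sequence is unique. So $\gamma_s$ is well defined, with $\gamma_s(0)=p_1$ and $\gamma_s(1)=sp_1$.

If $t$ and $t'$ lie in the same interval of level $n+1$, then $\gamma_s(t)$ and $\gamma_s(t')$ are both ahead of its curve $x_{n+1}$. So $(\gamma_s(t)|\gamma_s(t'))\geq n-A-4\de$, by \eqref{eq:close}. The intervals of level $n+1$ containing $t$ cover a neighborhood of $t$. Hence $\gamma_s$ is continuous. \qed

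\end{document}
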